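\documentclass[reqno,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\gm}{\mathfrak{m}}

\begin{document}

\title{Transcendence of $e\pi$ and $\log\pi$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that $\pi e^\alpha$ is transcendental for every algebraic number $\alpha$. In particular $e\pi$, $\pi/e$ and $\log\pi$ are transcendental. The same holds with $\pi$ replaced by $\Omega/\pi$, where $\Omega$ is any non-zero period or quasi-period of an elliptic curve defined over $\Qbar$. As an application, we obtain the transcendence of the logarithms of arithmetic-geometric means of algebraic numbers, and of periods of elliptic curves with complex multiplication. The proof uses many formulas of Ramanujan's type at once, and an auxiliary function which is an $E$-function of one variable and a $G$-function of another.
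\end{abstract}

\section{Introduction}

Hermite and Lindemann proved that $e$ and $\pi$ are transcendental. Whether $e\pi$, $\pi/e$ and $\log \pi$ are transcendental, or even irrational, is a classical problem. Schanuel's conjecture predicts a positive answer (see \cite{WaOpen}). In this paper we solve this problem, and its analogue for periods of elliptic curves. Throughout, $\Qbar$ is the algebraic closure of $\Q$ in $\C$.

\begin{theo}\label{theo:pi}
For any $\alpha\in\Qbar$, the number $\pi e^{\alpha}$ is transcendental.
\end{theo}

Equivalently, every determination of $\log(\theta\pi)$ is transcendental, for any $\theta\in\Qbar^*$. Thus
$$
e\pi,\qquad \pi/e,\qquad \log\pi,\qquad \zeta'(0)=-\tfrac12\log(2\pi)
$$
are transcendental. To our knowledge, none of them was known to be irrational. It is elementary that $e+\pi$ and $e\pi$ cannot both be algebraic. Brownawell \cite{Br} and Waldschmidt \cite{Wa73} proved that $e$ and $\pi$ are algebraically independent if $e^{\pi^2}$ is algebraic, and Nesterenko \cite{Ne} proved that $\pi$ and $e^\pi$ are algebraically independent. The Siegel--Shidlovskii method (see \cite{AF} for its present state) describes the algebraic relations between $e^\alpha$ and other values of $E$-functions, but $\pi$ is not expected to be such a value.

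Our second result deals with numbers outside the scope of Schanuel's conjecture. We count holomorphic differentials among those of the second kind.

\begin{theo}\label{theo:ell}
Let $E$ be an elliptic curve and $\varpi$ a differential of the second kind on $E$, both defined over $\Qbar$. Let $\Omega=\int_\gamma\varpi$, with $\gamma\in H_1(E(\C),\Z)$, be a non-zero period of $\varpi$. Then $e^\alpha\,\Omega/\pi$ is transcendental for any $\alpha\in\Qbar$.
\end{theo}

The case $\alpha=0$ is classical (see Schneider \cite{Sch} and Chudnovsky \cite{ChBook}). The general case is predicted by Andr\'e's generalized period conjecture for $1$-motives (see \cite{Be}).

\begin{coro}\label{coro}
Let $\xi$ be one of the following numbers:
\begin{enumerate}
\item[$(i)$] the arithmetic-geometric mean of two distinct positive algebraic numbers;
\item[$(ii)$] a non-zero period of a holomorphic differential on an elliptic curve with complex multiplication, both defined over $\Qbar$.
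\end{enumerate}
Then $\xi e^\alpha$ is transcendental for any $\alpha\in\Qbar$. In particular $\log\xi$ is transcendental.
\end{coro}

For instance, this applies to $\Gamma(1/4)^2/\sqrt\pi$ and $\Gamma(1/3)^3/\pi$.

\medskip

Both theorems follow from one criterion, which involves the $G$-functions
$$
F(t)=\sum_{n=0}^\infty\binom{2n}{n}^2\Big(\frac t{16}\Big)^n,\qquad G(t)=t(1-t)F'(t).
$$
We denote by $Y(t)$ the column vector with coordinates $F(t)$ and $G(t)$. We identify a binary form $b(X)=\sum_{i=0}^k b_iX_1^{k-i}X_2^i$ with the point $(b_0,\ldots,b_k)$ of $\C^{k+1}$, and we write $\hgt$ for the absolute logarithmic Weil height.

\begin{defi}
A {\em representation of degree $k$} of $\xi\in\C^*$ is a pair $(t,b)$, where $t\in\Qbar$, $0<|t|<1$, and $b$ is a binary form of degree $k$ with algebraic coefficients, such that
$$
b(Y(t))=\xi .
$$
\end{defi}

The identities behind Ramanujan's series for $1/\pi$ are representations of degree $2$ (see \cite{Ra,BB,CC}). Our criterion asserts that an algebraic multiple of $e^\alpha$ cannot have many representations with $t$ very close to $0$.

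\begin{theo}\label{theo:crit}
Let $\xi\in\C^*$ and $k\in\{1,2\}$. Assume that for every sufficiently large integer $u$, upon letting $h=u^{30}$, there exist at least $h^k/u$ representations $(t,b)$ of $\xi$ of degree $k$ such that:
\begin{enumerate}
\item[$(i)$] the numbers $t$ are pairwise distinct, and $|t|\le e^{-h}$;
\item[$(ii)$] $[\Q(t,b_0,\ldots,b_k):\Q]\le hu$ and $\hgt(t)\le u$;
\item[$(iii)$] if $k=2$, the discriminants of the forms $b$ are pairwise distinct non-zero integers.
\end{enumerate}
Then $\xi e^\alpha$ is transcendental for any $\alpha\in\Qbar$.
\end{theo}

No bound is required on the height of $b$, and the exponent $30$ has not been optimized.

Let us outline the proof, neglecting powers of $u$. If $e^\alpha/\xi$ is algebraic, the representations provide algebraic points on the analytic hypersurface $b(Y(t))=e^z$. Together with their conjugates, they make up about $h^{k+1}$ points. We construct a polynomial $P(z,t,b)$, of degree about $h$ in $b$, whose restriction to this hypersurface is very small for $z=\alpha$ and $|t|\le e^{-h}$. By Liouville's inequality, $P$ vanishes to high order at all these points along two vector fields $D_1$ and $D_2$. The first comes from the differential equation of $e^z$, the second from that of $Y$. Since $b$ has $k+1$ coordinates, $h^{k+1}$ points would not be enough for a contradiction if the orders of vanishing were comparable to the degrees of $P$ in $z$ and $t$. The main point is that $D_1$ has constant coefficients, so that iterating it produces no factorial. This allows us to reach an order of vanishing along $D_1$ which is $h$ times the degree in $z$. A multiplicity estimate then shows that $P=0$.

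Several ingredients are borrowed from earlier work. Treating the coefficients of $b$ as variables subject to the adjoint differential system is Chudnovsky's idea of graded Pad\'e approximation \cite{ChGraded}; see also Fischler and Rivoal \cite{FR}. Algebraic points close to a cusp, produced by isogenies, appear in the proof of the Mahler--Manin conjecture \cite{BDGP}, and Andr\'e \cite{An} has studied the transcendence of elliptic periods by means of $G$-functions. Denominators are estimated as in Galochkin \cite{Ga}, and the multiplicity estimate follows the pattern of Philippon's \cite{Ph}.

The argument is multiplicative in an essential way, because $D_1$ acts on $b$ by homotheties. It does not prove that $e+\pi$ is irrational, nor that $e$ and $\pi$ are algebraically independent.

\medskip

We introduce $D_1$ and $D_2$ in \S\ref{sec:system} and prove the multiplicity estimate in \S\ref{sec:mult}. Theorem~\ref{theo:crit} is proved in \S\ref{sec:crit}. In \S\ref{sec:appli} we construct the representations needed for Theorems~\ref{theo:pi} and \ref{theo:ell}, and deduce Corollary~\ref{coro}. The letters $c_1,c_2,\ldots$ denote positive absolute constants.

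\section{The Legendre system}\label{sec:system}

\subsection{Classical properties}

Let $T=t(1-t)$ and $U=\C\setminus\{0,1\}$. The hypergeometric equation $(TF')'=F/4$ reads
\begin{equation}\label{eq:system}
Y'=AY,\qquad A=\begin{pmatrix}0&1/T\\ 1/4&0\end{pmatrix}.
\end{equation}
The trace of $A$ is zero. Hence for $t_0\in U$, the solution matrix $W(t)$ such that $W(t_0)$ is the identity has determinant $1$. The monodromy group of \eqref{eq:system} is generated by two non-commuting unipotent matrices, so it is Zariski dense in $\SL_2(\C)$. In particular $F$ and $G$ are linearly independent over $\C(t)$.

Define matrices $A_s$ by $W^{(s)}=A_sW$; the entries of $T^sA_s$ belong to $\Q[t]$. By the Chudnovskys' theorem \cite[Chap.~VIII, Theorem~1.5]{DGS}, a system with a solution whose coordinates are $G$-functions, linearly independent over $\Qbar(t)$, satisfies Galochkin's condition. This means that there exist positive integers $q_s\le c_1^s$, for $s\ge0$, such that
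\begin{equation}\label{eq:galochkin}
q_s\,T^mA_m/m!\in M_2(\Z[t])\quad\text{for } 0\le m\le s.
\end{equation}

\subsection{Two derivations}

Let $k\in\{1,2\}$ and $\calX=\C\times U\times\C^{k+1}$, with coordinates $(z,t,b)$. Let $B(t)$ be the matrix of the endomorphism $b\mapsto-\nabla b(X)\cdot A(t)X$ of the space of binary forms of degree $k$. The entries of $TB$ are polynomials of degree at most $2$ with rational coefficients. We set
$$
D_1=\frac{\partial}{\partial z}+\sum_{i=0}^kb_i\frac{\partial}{\partial b_i},\qquad
D_2=\frac{\partial}{\partial t}+\sum_{i=0}^k(B(t)b)_i\frac{\partial}{\partial b_i}.
$$
These derivations commute. Their integral surface through $(\alpha,t_0,b)\in\calX$ is
\begin{equation}\label{eq:leaf}
(z,t)\longmapsto\big(z,\,t,\,e^{z-\alpha}\,b\circ W(t)^{-1}\big).
\end{equation}

We say that an irreducible Zariski closed subset $Z$ of $\calX$ is {\em $D_a$-stable} if $D_a$ maps its ideal into itself. By Taylor's formula, $Z$ then contains the integral curve of $D_a$ through each of its points. We denote by $O(b)$ the orbit of a form $b$ under $\SL_2(\C)$.

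\begin{lem}\label{lem:leaf}
Let $Z\subset\calX$ be irreducible and Zariski closed, and let $(\alpha,t_0,b)\in Z$.
\begin{enumerate}
\item[$(i)$] If $Z$ is $D_1$-stable, it contains $\C\times\{t_0\}\times\C b$.
\item[$(ii)$] If $Z$ is $D_2$-stable, it contains $\{\alpha\}\times U\times O(b)$.
\end{enumerate}
\end{lem}

\begin{proof}
Assertion $(i)$ holds because $e^z$ is transcendental over $\C(z)$. For $(ii)$, we continue the integral curve along loops in $U$. This shows that $(\alpha,t_0,b\circ g^{-1})\in Z$ for any $g$ in the monodromy group, and therefore for any $g\in\SL_2(\C)$. We conclude by following the integral curves through these points, since $\det W=1$.
\end{proof}

Let $P$ be a polynomial with complex coefficients. We say that it has {\em degrees at most $(N,H,M)$} if $\deg_zP\le N$, $\deg_tP\le H$, and its total degree in $b$ is at most $M$. For $i,j\ge0$ we let
$$
P_{i,j}=\frac{T^j}{j!}D_1^iD_2^jP .
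$$
We have
\begin{equation}\label{eq:rec}
(j+1)P_{i,j+1}=(TD_2-jT')P_{i,j},
\end{equation}
so that $P_{i,j}$ is a polynomial of degrees at most $(N,H+2j,M)$.

The polynomial we shall construct has the form
\begin{equation}\label{eq:P}
P=\sum_{l=0}^N\sum_{m=0}^H\sum_{|\mu|\le M}a_{l,m,\mu}\frac{z^l}{l!}\Big(\frac t{16}\Big)^mb^\mu,\qquad a_{l,m,\mu}\in\Z,
\end{equation}
where $\mu\in\N^{k+1}$. We put $\|P\|=\sum|a_{l,m,\mu}|$. The {\em length} of a polynomial is the sum of the moduli of its coefficients.

\begin{lem}\label{lem:size}
Let $P$ be given by \eqref{eq:P}, with $M\ge2$ and $H\ge c_2M$. Let $i\ge0$ and $0\le j\le5H$. Then $P_{i,j}$ has length at most $e^{38H}(M+1)^i\|P\|$, and there is a positive integer $\Delta\le N!\,M^{c_3H}$ such that $\Delta P_{i,j}\in\Z[z,t,b]$.
\end{lem}

\begin{proof}
The polynomial $D_1^iP$ is again of the form \eqref{eq:P}, and $\|D_1^iP\|\le(M+1)^i\|P\|$. When $j\le 5H$, the operator $TD_2-jT'$ maps a monomial of degrees at most $(N,11H,M)$ to a polynomial of length at most $22H+c_2M+15H\le38H$, for a suitable $c_2$. The bound on the length follows from \eqref{eq:rec}, since $(38H)^j/j!\le e^{38H}$.

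By Taylor's formula along \eqref{eq:leaf}, $P_{i,j}$ is the coefficient of $\sigma^j$ in
$$
(D_1^iP)\big(z,\,t+T\sigma,\,b\circ\widetilde W^{-1}\big),\qquad\text{where }\ \widetilde W=\sum_{s\ge0}\frac{T^sA_s}{s!}\sigma^s .
$$
Since $\det\widetilde W=1$, the entries of $\widetilde W^{-1}$ are those of $\widetilde W$ up to sign and order. Therefore $N!\,16^HP_{i,j}$ is a linear combination, with coefficients in $\Z[z,t,b]$, of products of at most $2M$ factors. The $n$-th factor is an entry of some $T^{s_n}A_{s_n}/s_n!$, and $\sum s_n\le5H$. If the factors are ordered so that $s_1\ge s_2\ge\cdots$, then $s_n\le5H/n$. By \eqref{eq:galochkin} we may take
$$
\Delta=N!\,16^H\prod_{n=1}^{2M}q_{\lfloor5H/n\rfloor}\le N!\,16^Hc_1^{5H(1+\log (2M))}.\qedhere
$$
\end{proof}

\section{A multiplicity estimate}\label{sec:mult}

\subsection{Statement of Theorem \ref{theo:mult}}

In this section we prove the following result. Its useful feature is the denominator $L$ in the first term of \eqref{eq:mult}.

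\begin{theo}\label{theo:mult}
Let $N,H,M,L,\kappa$ be positive integers such that $M\le LN$ and $H\ge24NM^3$. Let $\alpha\in\C$, and let $\calS$ be a finite set of points $(\alpha,t,b)\in\calX$ with $b\ne0$ and with pairwise distinct coordinates $t$. If $k=2$, assume that the discriminants of these forms $b$ are non-zero, and that each value of the discriminant occurs for at most $\kappa$ points of $\calS$.

Assume that there is a polynomial $P\ne0$, of degrees at most $(N,H,M)$, such that $P_{i,j}$ vanishes on $\calS$ whenever $0\le i\le5LN$ and $0\le j\le5H$. Then
\begin{equation}\label{eq:mult}
\operatorname{Card}\calS\le c_4\Big(\frac{M^{k+1}}L+M^k+\frac{\kappa M}L\Big).
\end{equation}
\end{theo}

\subsection{Upper and lower bounds for multiplicities}

Let $I$ be an ideal of a polynomial ring over $\C$, and $Z$ an irreducible component of its zero set. We denote by $\calO$ the local ring of the ambient space at the generic point of $Z$, by $\gm$ its maximal ideal, and by $\ell(Z)$ the length of the $\calO$-module $\calO/I\calO$. The upper bound we need is a form of B\'ezout's theorem.

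\begin{lem}\label{lem:bezout}
Let $I\subset\C[x_1,\ldots,x_m]$ be generated by polynomials of degree at most $d_j\ge1$ in $x_j$ for each $j$. Let $J\subset\{1,\ldots,m\}$ have cardinality $n\ge 1$. Then
$$
\sum_Z\ell(Z)\le n!\prod_{j\in J}d_j,
$$
where the sum is over the components $Z$ such that $(x_j)_{j\notin J}$ is a transcendence basis of $\C(Z)$ over $\C$.
\end{lem}

\begin{proof}
Extend scalars to an algebraic closure of $\C(x_j,\,j\notin J)$. Each $Z$ in the sum gives rise to isolated zeros of $I$ in the affine $n$-space, whose multiplicities add up to at least $\ell(Z)$. Take $n$ general linear combinations of the generators. They have finitely many common zeros outside the zero set of $I$. So the previous points remain isolated zeros, and their multiplicities do not decrease. These polynomials define $n$ divisors of multidegree $(d_j)_{j\in J}$ on $(\mathbb P^1)^n$, with intersection number $n!\prod_{j\in J}d_j$. On this variety every part of the intersection has a non-negative contribution \cite[\S12.2]{Fu}, and the lemma follows.
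\end{proof}

\begin{lem}\label{lem:length}
Let $I\subset\C[z,t,b]$ be an ideal and $Z$ a component of its zero set in $\calX$. Assume that $D_1^iD_2^j(I\calO)\subset\gm$ for $0\le i\le S_1$ and $0\le j\le S_2$.
\begin{enumerate}
\item[$(i)$] If $Z$ is not $D_a$-stable, where $a\in\{1,2\}$, then $\ell(Z)>S_a$.
\item[$(ii)$] If $Z$ is not $D_1$-stable and $t$ is constant on $Z$, then $\ell(Z)>S_1S_2$.
\end{enumerate}
\end{lem}

\begin{proof}
If $Z$ is not $D_a$-stable, there is $g\in\gm$ such that $D_ag\notin\gm$. For any $i$ we have $D_a^i(g^i)\equiv i!\,(D_ag)^i\not\equiv0 \bmod \gm$, and $D_a^{i'}(g^i)\in\gm$ if $i'<i$. Hence $g^{S_a}\notin I\calO$. Since $\gm^{\ell(Z)}\subset I\calO$, this proves $(i)$.

For $(ii)$, take such a $g$ with $a=1$, and let $t_0$ be the value of $t$ on $Z$. Order the pairs $(i,j)\in\{0,\ldots,S_1\}\times\{0,\ldots,S_2\}$ first according to $j$, then according to $i$. For an initial segment $\Sigma$, let
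$$
I_\Sigma=\{f\in\calO:\ D_1^iD_2^jf\in\gm\text{ for all }(i,j)\in\Sigma\}.
$$
By Leibniz' formula this is an ideal, and it contains $I\calO$. Consider $f=g^i(t-t_0)^j$, and recall that $D_1t=0$ and $D_2t=1$. Modulo $t-t_0$, the element $D_1^{i'}D_2^{j'}f$ is zero if $j'<j$, and equal to $j!\,D_1^{i'}(g^i)$ if $j'=j$. Thus $(i,j)$ is the first pair $(i',j')$ for which this element is not in $\gm$. The ideals $I_\Sigma$ therefore form a strictly decreasing chain of length $(S_1+1)(S_2+1)$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:mult}}

For $0\le r\le5$, let $I_r$ be the ideal generated by the $P_{i,j}$ with $i\le rLN$ and $j\le rH$, and let $V_r$ be its zero set in $\calX$. Then $\calS\subset V_5\subset\cdots\subset V_0$ and $\dim V_0\le4$. At each point of $\calS$, two consecutive sets $V_r$ and $V_{r+1}$ have the same local dimension. This point then lies on an irreducible component $Z$ of $V_r$ which is contained in $V_{r+1}$.

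It is enough to fix $r\le4$ and to bound the number of points of $\calS$ on such components. Let $Z$ be one of them, containing $(\alpha,t_0,b)\in\calS$, and let $\ell(Z)$ be its multiplicity with respect to $I_r$. Since $Z\subset V_{r+1}$, Leibniz' formula shows that Lemma~\ref{lem:length} applies with $S_1=LN$ and $S_2=H$. The generators of $I_r$ have degrees at most $(N,9H,M)$. We apply Lemma~\ref{lem:bezout} with these degrees, and sum over the relevant sets $J$, of which there are at most $2^5$. We distinguish three cases. In the first two, $Z$ contains only one point of $\calS$.

\medskip

{\em Case 1: $t$ is constant on $Z$, and $Z$ is not $D_1$-stable.} Then $\ell(Z)>LNH$. The sum of the multiplicities of all components of $V_r$ is at most $c_5NHM^{k+1}$. So this case accounts for at most $c_5M^{k+1}/L$ points.

\medskip

{\em Case 2: $t$ is constant on $Z$, and $Z$ is $D_1$-stable.} Since $D_2t=1$, the set $Z$ is not $D_2$-stable, and $\ell(Z)>H$. By Lemma~\ref{lem:leaf}$(i)$ and since $b\neq0$, the coordinate $z$ and one of the coordinates $b_i$ are algebraically independent on $Z$. We may include both in a transcendence basis, so the sum of $\ell(Z)$ over these components is at most $c_6HM^k$. This case accounts for at most $c_6M^k$ points.

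\medskip

{\em Case 3: $t$ is not constant on $Z$.} We choose a transcendence basis that contains $t$. Then $\ell(Z)\le24NM^3\le H$, so that $Z$ is $D_2$-stable by Lemma~\ref{lem:length}$(i)$. By Lemma~\ref{lem:leaf}$(ii)$, it contains
$$
Z'=\{\alpha\}\times U\times O(b).
$$
If $k=1$, then $O(b)$ is the set of all non-zero linear forms. If $k=2$, it is the set of all quadratic forms with the same discriminant as $b$. In both cases $Z'$ has codimension $k$ in $\calX$, and $\C\cdot O(b)$ is Zariski dense in $\C^{k+1}$. As $Z\neq\calX$, Lemma~\ref{lem:leaf}$(i)$ shows that $Z$ is not $D_1$-stable. Hence $\ell(Z)>LN$.

If $Z$ were a hypersurface, Lemma~\ref{lem:bezout} would give $\ell(Z)\le\max(N,M)\le LN$. Therefore $k=2$ and $Z=Z'$, so that $Z$ contains at most $\kappa$ points of $\calS$. The variables outside the transcendence basis are now $z$ and one of the $b_i$. Hence the sum of $\ell(Z)$ over these components is at most $6NM$, and this case accounts for at most $6\kappa M/L$ points.

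\medskip

Adding the three bounds for $r=0,\ldots,4$ gives \eqref{eq:mult}.\qed

\section{Proof of Theorem \ref{theo:crit}}\label{sec:crit}

\subsection{Parameters and algebraic points}\label{ssec:points}

We argue by contradiction. Changing $\alpha$ to $-\alpha$, we assume that $\alpha$ and $\theta=e^\alpha/\xi$ are both algebraic. Let $\K=\Q(\alpha,\theta)$ and $\delta=[\K:\Q]$. We fix an integer $u$, large in terms of $\delta$ and large enough for the hypothesis of the theorem to apply. We set
$$
h=u^{30},\qquad L=hu^3,\qquad M=36hu^9 .
$$
Then we let the integer $N$ tend to infinity, with
$$
H=\lceil N\log N\rceil .
$$
The symbols $O$ and $o$ in this section refer to $N\to\infty$. They may depend on $u$, $\alpha$, $\theta$ and on the representations. In particular $N=o(H)$.

To each of the given representations $(t,b)$ of $\xi$ we attach the point $(\alpha,t,\theta b)$ of $\calX$. We obtain a set $\calR$ of at least $h^k/u$ points, which we may assume finite. Every $(\alpha,t_0,b)\in\calR$ satisfies
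\begin{equation}\label{eq:points}
b(Y(t_0))=e^\alpha,\qquad0<|t_0|\le e^{-h},\qquad[\K(t_0,b):\K]\le hu,\qquad\hgt(t_0)\le u .
\end{equation}
Consider the conjugates over $\K$ of the points of $\calR$. We keep one of them for each value taken by the coordinate $t$, and call $\calS$ the resulting set.

If $k=2$, the discriminants at the points of $\calR$ are pairwise distinct elements of $\K^*$. Two points of $\calS$ with the same discriminant are thus conjugate over $\K$. So for both values of $k$, the set $\calS$ satisfies the assumptions of Theorem~\ref{theo:mult} with $\kappa=hu$.

We claim that
\begin{equation}\label{eq:card}
\operatorname{Card}\calS\ge\frac{h^{k+1}}{\delta u^2}.
\end{equation}
Indeed, let $f$ be the minimal polynomial over $\Q$ of one of the numbers $t_0$. Let $n$ be its degree, and $n'$ the number of points of $\calR$ at which $t$ is a root of $f$. Then
$$
nu\ge n\hgt(1/t_0)\ge\sum_{f(t)=0}\log^+|1/t|\ge n'h .
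$$
Now $t_0$ has at least $n/\delta\ge n'h/(\delta u)$ conjugates over $\K$, and they are roots of $f$. Summing over the distinct polynomials $f$ gives \eqref{eq:card}.

\subsection{Construction of the auxiliary polynomial}

For $x=(x_1,\ldots,x_k)$, let $\beta(t,x)$ be the binary form of degree $k$ with coefficients
$$
\beta_0=F(t)^{-k}\Big(1-\sum_{i=1}^kx_iF(t)^{k-i}G(t)^i\Big),\qquad\beta_i=x_i\quad(1\le i\le k).
$$
For $|t|\le1/2$ we have $|F(t)-1|\le F(1/2)-1<1/2$. So $\beta$ is holomorphic there, and as $x$ varies it describes all forms that take the value $1$ at $Y(t)$. Moreover $F$, $G$ and $1/F$ belong to $\Z[[t/16]]$.

Let $P$ be given by \eqref{eq:P}, with unknown coefficients. We expand
\begin{equation}\label{eq:R}
R(z,t,x):=P\big(z,t,e^z\beta(t,x)\big)=\sum_{s,n\ge0}\ \sum_{|\nu|\le M}r_{s,n,\nu}\frac{z^s}{s!}\Big(\frac t{16}\Big)^nx^\nu ,
\end{equation}
where $\nu\in\N^k$. The coefficient of $z^s/s!$ in $e^{|\mu|z}z^l/l!$ is an integer of modulus at most $(M+1)^s$. The coefficient of $(t/16)^nx^\nu$ in $(t/16)^m\beta^\mu$ is also an integer. Its modulus is at most $c_7^M32^n$, by Cauchy's inequality on $|t|=1/2$, $|x_i|=1$. Hence $r_{s,n,\nu}$ is a linear form in the $a_{l,m,\mu}$, with integer coefficients of modulus at most
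\begin{equation}\label{eq:coeff}
c_7^M(M+1)^s32^n .
\end{equation}
We require that
\begin{equation}\label{eq:vanish}
r_{s,n,\nu}=0\quad\text{for all }\ s<6LN,\quad n<u^3H,\quad|\nu|\le M .
\end{equation}
The number of unknowns divided by the number of equations is
$$
\frac{(N+1)(H+1)\binom{M+k+1}{k+1}}{6Lu^3NH\binom{M+k}k}\ge\frac M{18Lu^3}=2u^3 .
$$
Recall Siegel's lemma: $\mathcal M$ homogeneous linear equations in $\mathcal N>\mathcal M$ unknowns, with integer coefficients bounded by $\mathcal B\ge1$, have a non-zero integer solution bounded by $(\mathcal N\mathcal B)^{\mathcal M/(\mathcal N-\mathcal M)}$. Here the exponent is at most $u^{-3}$, and by \eqref{eq:coeff} we have $\log(\mathcal N\mathcal B)\le u^3H\log32+o(H)$. Since $\log 32<4$, for large $N$ we obtain $P\ne0$ satisfying \eqref{eq:vanish} and
\begin{equation}\label{eq:norm}
\|P\|\le e^{4H}.
\end{equation}

\subsection{Vanishing at the algebraic points}

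\begin{lem}\label{lem:vanish}
If $N$ is large enough, then $P_{i,j}$ vanishes on $\calS$ for $0\le i\le5LN$ and $0\le j\le5H$.
\end{lem}

\begin{proof}
As $P_{i,j}$ has rational coefficients, it is enough to prove that $v=P_{i,j}(\alpha,t_0,b)$ is zero for any $(\alpha,t_0,b)\in\calR$. All estimates below are uniform in $i$ and $j$.

We begin with an upper bound. On the disk $|t-t_0|\le|t_0|/2$ we have $Y(t)=W(t)Y(t_0)$. By \eqref{eq:points}, the form $e^{-\alpha}\,b\circ W(t)^{-1}$ takes the value $1$ at $Y(t)$. It is therefore equal to $\beta(t,x(t))$, where $x(t)$ is holomorphic on the disk and independent of $N$. The restriction of $P$ to the surface \eqref{eq:leaf} is thus $R(z,t,x(t))$, so that
\begin{equation}\label{eq:v}
v=\frac{T(t_0)^j}{j!}\,g^{(j)}(t_0),\qquad\text{where }\ 
g(t)=\frac{\partial^iR}{\partial z^i}(\alpha,t,x(t)).
\end{equation}
By \eqref{eq:R},
$$
g(t)=\sum_{s,n,\nu}r_{s+i,n,\nu}\frac{\alpha^s}{s!}\Big(\frac t{16}\Big)^nx(t)^\nu .
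$$
On the disk we have $2|t|\le3e^{-h}\le e^{-h/2}$, and moreover $(M+1)^i=e^{O(N)}$. By \eqref{eq:coeff} and \eqref{eq:norm}, the terms with given $s$ and $n$ contribute at most
$$
e^{4H+o(H)}\,\frac{((M+1)|\alpha|)^s}{s!}\,e^{-hn/2}.
$$
By \eqref{eq:vanish}, they are zero unless $s\ge LN$ or $n\ge u^3H$. Since $\log((LN)!)\ge LH-o(H)$ and $hu^3=L$, we obtain
$$
|g(t)|\le e^{4H+o(H)}\big(e^{-LH}+e^{-LH/2}\big).
$$
Cauchy's inequality in \eqref{eq:v} gives $|v|\le(2|1-t_0|)^j\max|g|\le4^{5H}\max|g|$. For large $N$ we conclude that
\begin{equation}\label{eq:upper}
|v|\le e^{12H-LH/2}\le e^{-hu^3H/3}.
\end{equation}

Now assume that $v\ne0$. We use Liouville's inequality \cite[Proposition~3.14]{WaBook}. Let $Q$ be a polynomial with integer coefficients, of length $\Lambda$ and of degree at most $d_m$ in the $m$-th variable. If the numbers $y_m$ lie in a number field of degree $D$ and $Q(y)\ne0$, then
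$$
\log|Q(y)|\ge-D\Big(\log\Lambda+\sum_md_m\hgt(y_m)\Big).
$$
We apply it to $Q=\Delta P_{i,j}$, with $\Delta$ as in Lemma~\ref{lem:size}. We have $\log N!\le H$, $\log M\le u$ and $i\log(M+1)=o(H)$. So Lemma~\ref{lem:size} and \eqref{eq:norm} show that $\log\Delta$ and $\log\Lambda$ are at most $c_8uH$. Next, $D\le\delta hu$ by \eqref{eq:points}, and
$$
N\hgt(\alpha)+11H\hgt(t_0)+M\sum_{m=0}^k\hgt(b_m)\le11uH+o(H).
$$
Therefore $\log|v|\ge-c_9\,\delta\,hu^2H$. This contradicts \eqref{eq:upper}, since we may assume $u>3c_9\delta$.
\end{proof}

\subsection{End of the proof}

For large $N$ we have $M\le LN$ and $H\ge24NM^3$. By Lemma~\ref{lem:vanish}, Theorem~\ref{theo:mult} applies to $P$ and $\calS$ with $\kappa=hu$. Together with \eqref{eq:card}, it gives
$$
\frac{h^{k+1}}{\delta u^2}\le c_4\Big(\frac{(36hu^9)^{k+1}}{hu^3}+(36hu^9)^k+36hu^7\Big)\le c_{10}\,h^ku^{24}.
$$
Thus $u^{30}=h\le c_{10}\,\delta u^{26}$, which is false since $u$ is large in terms of $\delta$. Theorem~\ref{theo:crit} is proved.\qed

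\section{Application to $\pi$ and to elliptic periods}\label{sec:appli}

In this section $h=u^{30}$, and asymptotic notation refers to $u\to\infty$.

\subsection{Periods of the Legendre family}

We recall some classical facts (see \cite{BB} and \cite{SilAdv}). Let $E_t$ be the curve $y^2=x(x-1)(x-t)$. Its $j$-invariant is $j(E_t)=256(t^2-t+1)^3/T^2$. If $t$ is algebraic, it follows that
\begin{equation}\label{eq:tj}
[\Q(t):\Q(j(E_t))]\le6,\qquad\hgt(t)\le\hgt(j(E_t))+O(1).
\end{equation}
Let $\lambda(\tau)=16q-128q^2+\cdots$, with $q=e^{\ii\pi\tau}$, be the modular lambda function. If $\operatorname{Im}\tau$ is large, then $\lambda$ is an injective function of $q$, and
\begin{equation}\label{eq:lambda}
0<|\lambda(\tau)|\le32e^{-\pi\operatorname{Im}\tau}.
\end{equation}
For such $\tau$ and $t=\lambda(\tau)$, the period lattice of $\omega_t=\dd x/y$ is $2\pi F(t)(\Z+\tau\Z)$. We identify $E_t(\C)$ with $\C/(\Z+\tau\Z)$ accordingly, and denote by $\gamma_1$, $\gamma_2$ the cycles that correspond to $1$, $\tau$.

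The differential $\eta_t=T\,\dd x/(2(x-t)y)$ is of the second kind, and its periods are obtained by applying $T\frac{\dd}{\dd t}$ to those of $\omega_t$. Let $\Pi(\gamma)$ be the column vector with coordinates $\int_\gamma\omega_t$ and $\int_\gamma\eta_t$. Then
\begin{equation}\label{eq:legendre}
\Pi(\gamma_1)=2\pi Y(t),\qquad\det\big(\Pi(\gamma_1),\Pi(\gamma_2)\big)=4\pi^2TF^2\frac{\dd\tau}{\dd t}=-4\ii\pi .
\end{equation}
The last equality is Legendre's relation: the determinant is constant because $A$ has trace zero, and $\dd\tau/\dd t\sim1/(\ii\pi t)$ as $t\to0$. In particular $\omega_t$ and $\eta_t$ form a basis of the de Rham cohomology $H^1_{\rm dR}(E_t)$ over any subfield of $\C$ that contains $t$.

\subsection{Proof of Theorem \ref{theo:pi}}

We apply Theorem~\ref{theo:crit} with $\xi=1/\pi$ and $k=2$. Let $d$ run through the primes $d\equiv1\bmod4$ such that $h^2\le d\le2h^2$. For large $u$ there are at least $h^2/u$ of them. Put $t=\lambda(\ii\sqrt d)$. These numbers are pairwise distinct and $|t|\le e^{-h}$ by \eqref{eq:lambda}, so that condition $(i)$ holds.

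The curve $E_t$ has complex multiplication by $\Z[\ii\sqrt d]$, the maximal order of discriminant $-4d$. Let $\varphi$ be the multiplication by $\ii\sqrt d$. It maps $\gamma_1$ to $\gamma_2$, and it is defined over $\Q(t,\ii\sqrt d)$ by \cite[Chap.~II, Theorem~2.2]{SilAdv}. Its action on $H^1_{\rm dR}(E_t)$ yields a matrix $\Phi$, with entries in this field, such that $\Pi(\varphi_*\gamma)=\Phi\,\Pi(\gamma)$ for any cycle $\gamma$. Like $\varphi_*$, this matrix has trace $0$ and determinant $d$. We set
$$
b(X)=\ii\det(X,\Phi X).
$$
By \eqref{eq:legendre},
$$
b(Y(t))=\frac{\ii}{4\pi^2}\det\big(\Pi(\gamma_1),\Pi(\gamma_2)\big)=\frac1\pi .
$$
The discriminant of $b$ is $4\det\Phi-(\operatorname{tr}\Phi)^2=4d$, so that condition $(iii)$ holds.

It remains to check $(ii)$. The number $j(E_t)$ is an algebraic integer, and its degree is the class number of $\Q(\ii\sqrt d)$ (see \cite[Chap.~II]{SilAdv}). By Siegel's theorem \cite{Sie}, this class number is $d^{1/2+o(1)}$. Since the coefficients of $b$ lie in $\Q(t,\ii,\sqrt d)$, we deduce from \eqref{eq:tj} that
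$$
[\Q(t,b_0,b_1,b_2):\Q]\le24\,d^{1/2+o(1)}\le hu .
$$
The conjugates of $j(E_t)$ are the numbers $j((-n+\ii\sqrt d)/a)$, where $(a,2n,a')$ runs through the reduced positive quadratic forms of discriminant $-4d$. For each of them,
$$
\log^+\Big|j\Big(\frac{-n+\ii\sqrt d}a\Big)\Big|\le\frac{2\pi\sqrt d}a+O(1).
$$
Here $2|n|\le a\le2\sqrt{d/3}$ and $n^2\equiv-d\bmod a$. In particular $a$ is prime to $d$. So for a given $a$, the number of forms is at most a constant times the number of divisors of $a$, hence at most $d^{o(1)}$. Using Siegel's theorem again, we obtain
$$
\hgt(j(E_t))\le O(1)+d^{-1/2+o(1)}\sum_{1\le a\le2\sqrt d}\frac{\sqrt d}a\le d^{o(1)}.
$$
By \eqref{eq:tj}, $\hgt(t)\le u$ for large $u$. Theorem~\ref{theo:crit} now shows that $e^\alpha/\pi$ is transcendental for any $\alpha\in\Qbar$, which is equivalent to Theorem~\ref{theo:pi}.\qed

\subsection{Proof of Theorem \ref{theo:ell}}

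We apply Theorem~\ref{theo:crit} with $\xi=\Omega/(2\pi)$ and $k=1$. Let $\K_1$ be a number field over which $E$ and $\varpi$ are defined. Dividing $\Omega$ by an integer, we may assume that $\gamma$ is primitive. Then $E(\C)\simeq\C/(\Z+\tau\Z)$ with $\operatorname{Im}\tau>0$, in such a way that $\gamma$ corresponds to $1$.

Let $p$ run through the primes such that $h\le p\operatorname{Im}\tau\le2h$. For large $u$ there are at least $h/u$ of them. Put $t=\lambda(p\tau)$. As before, condition $(i)$ holds.

The identity of $\C$ induces an isogeny $\psi:E_t\to E$ of degree $p$, with $\psi_*\gamma_1=\gamma$. Let us bound its field of definition. The kernel of the dual isogeny is one of the $p+1$ subgroups of order $p$ of $E$, so it is defined over an extension of $\K_1$ of degree at most $p+1$. The quotient $E'$ of $E$ by this subgroup is defined over the same field, and so is the isogeny $E'\to E$ dual to the projection. Adjoining $t$ multiplies the degree by at most $6$. Any given isomorphism $E_t\to E'$ is defined over a further extension of degree at most $6$, because there are at most $6$ such isomorphisms. Hence $t$ and $\psi$ are defined over an extension of $\K_1$ whose degree over $\Q$ is at most
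$$
36(p+1)[\K_1:\Q]\le hu .
$$
In $H^1_{\rm dR}(E_t)$ we can write $\psi^*\varpi=b_0\omega_t+b_1\eta_t$ with $b_0$, $b_1$ in this field. By \eqref{eq:legendre},
$$
\Omega=\int_{\gamma_1}\psi^*\varpi=2\pi\big(b_0F(t)+b_1G(t)\big),
$$
so that $(t,b)$ is a representation of $\xi$.

Finally, the stable Faltings height satisfies $h_F(E_t)\le h_F(E)+\frac12\log p$ by \cite[Lemma~5]{Fa}, and $\hgt(j(E_t))\le c_{11}\max(1,h_F(E_t))$ by \cite[Proposition~2.1]{SilH}. By \eqref{eq:tj}, $\hgt(t)=O(\log p)$, which is at most $u$ for large $u$. Thus condition $(ii)$ holds, and Theorem~\ref{theo:crit} applies.\qed

\subsection{Proof of Corollary \ref{coro}}

In both cases it is enough to write $1/\xi$ as an algebraic multiple of a number $\Omega/\pi$ as in Theorem~\ref{theo:ell}.

Let $a>a'>0$ be algebraic. By Gauss' formula \cite[Chap.~1]{BB}, their arithmetic-geometric mean is $a/F(t)$ with $t=1-(a'/a)^2$. Since $2\pi F(t)$ is a period of $\omega_t$, this settles case $(i)$.

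In case $(ii)$, write $\xi=\int_\gamma\omega$ with $\omega$ holomorphic, and let $\varphi\notin\Z$ be an endomorphism of the curve. On the de Rham cohomology over $\Qbar$, it has two distinct eigenvalues $\rho$ and $\overline\rho$, with $\varphi^*\omega=\rho\,\omega$. Let $\varpi$ be an eigenvector for $\overline\rho$. The determinant of the periods of $\omega$ and $\varpi$ along the independent cycles $\gamma$ and $\varphi_*\gamma$ is
$$
(\overline\rho-\rho)\,\xi\int_\gamma\varpi .
$$
By Legendre's relation it belongs to $\Qbar^*\pi$, so we may take $\Omega=\int_\gamma\varpi$.\qed

\def\refname{Bibliography}
\end{document}
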